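\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Sylvester--Gallai and Beck type theorems]{Sylvester--Gallai and Beck type theorems for topological line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Hirzebruch's inequality, a complex line arrangement that is not a pencil has a double or a triple point. For topological line arrangements, whose lines are locally flat spheres in $\bC P^2$, results of this kind have required special assumptions on the multiplicities. We prove Sylvester--Gallai and Beck type theorems without such assumptions. A topological arrangement of $d$ lines that is not a pencil has an intersection point of multiplicity $O(d^{1/4}\log^{3/4}d)$. If at most half of its lines are concurrent, it has at least $d^{4/3}/400$ intersection points. Counting alone gives bounds of order $d^{1/2}$ and $d$. As an application, a topologically realizable set of lines in a finite projective plane of order $q$ has $O(q^{4/3}\log q)$ elements.
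\end{abstract}

\maketitle

\section{Introduction}

A \textit{complex line arrangement} is a finite set of lines in $\bC P^2$. Its incidences are much more restricted than the axiom that two lines meet once would suggest. If the lines are not all concurrent, Hirzebruch's inequality \cite{hir} provides a point of multiplicity two or three, which is the complex form of the Sylvester--Gallai theorem. If there are $d$ lines and at most half of them are concurrent, the number of intersection points has order $d^2$. This is Beck's theorem \cite{beck} over the reals, and it holds over $\bC$ by the complex Szemer\'edi--Trotter theorem \cite{toth}. Both statements fail in finite projective planes, and it is natural to ask how much of them is explained by the topology of $\bC P^2$.

\textit{Topological line arrangements}, introduced by Ruberman and Starkston \cite{rub-sta}, are the setting for this question. Here the lines are replaced by locally flat $2$-spheres, any two of which meet once. Sugawara \cite{sug} proved that the cohomology ring of the complement is still the Orlik--Solomon algebra, while a single combinatorial type gives infinitely many homotopy types of complements. What remains unknown is which combinatorial types occur. In particular, Aceto and Golla \cite{ace-gol} ask whether there is always a double or a triple point, and they remark that the general problem seems out of reach.

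The known obstructions concern special combinatorial types. Projective planes over finite fields are not realizable \cite{rub-sta}. Aceto and Golla \cite{ace-gol} extended this to all finite projective planes, proved $n\geq k^2-5$ for $(n_k)$-configurations, and treated arrangements whose multiplicities are all even, all divisible by a prime power, or all equal. For smooth spheres, there are further results on odd multiplicities \cite{ace-gol} and on configurations \cite{AMP}. Conic-line arrangements with simple singularities are studied in \cite{gol-pok}. For an arbitrary arrangement of $d$ lines that is not a pencil, the de Bruijn--Erd\H{o}s theorem \cite{bru-erd} gives at least $d$ intersection points, and hence a point of multiplicity at most $\sqrt d+1$. These two bounds hold in finite planes as well. To our knowledge, neither order of magnitude had been improved for locally flat arrangements.

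In this paper we improve both exponents. As in the works above that blow up the arrangement, we require the multiple points to have the standard local model (Definition \ref{def:arr}). Our first main result is of Sylvester--Gallai type.

\begin{theorem}\label{thm:sg}
Let $\cA$ be a topological line arrangement with $d$ lines and $N$ intersection points that is not a pencil. Then $\cA$ has an intersection point of multiplicity less than
\[
150\,d^{1/4}(\log d)^{3/4}.
\]
More precisely, the number of such points is at least $\frac1{60}\sqrt{Nd/\log d}$.
\end{theorem}

A projective plane of order $q$ has $q^2+q+1$ lines. Theorem \ref{thm:sg} strengthens the non-realizability of finite planes: every realizable set of lines is a vanishing fraction of the plane.

\begin{theorem}\label{thm:plane}
There is an absolute constant $C$ with the following property. If $d$ lines of a finite projective plane of order $q$, Desarguesian or not, have the combinatorial type of a topological line arrangement, then $d\leq Cq^{4/3}\log q$.
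\end{theorem}

Our next result is of Beck type.

\begin{theorem}\label{thm:beck}
Let $\cA$ be a topological line arrangement with $d$ lines and $N$ intersection points. If at most $d-k$ of its lines are concurrent, where $k\geq1$, then
\[
N\geq\min\left\{\frac{kd}{128},\ \frac{d^{4/3}}{400}\right\}.
\]
\end{theorem}

For $k\leq d^{1/3}$ the order of magnitude is optimal, as is shown by a pencil together with $k$ generic lines. The theorems fall short of their complex counterparts. We do not decide whether a point of bounded multiplicity always exists, or whether $4/3$ can be replaced by $2$. The constants are not optimized, and the results are of interest for large $d$.

The topological input is the signature of branched double covers, used in this context in \cite{rub-sta,ace-gol} and going back to Hirzebruch's covers \cite{hir}. For each subarrangement $\cB$, it gives an inequality in which the points lying on an even number of lines of $\cB$ and those lying on an odd number enter with opposite signs (Theorem \ref{thm:parity}). When $\cB=\cA$ and all multiplicities are even, this is the inequality of Aceto and Golla. For a typical $\cB$ the two contributions cancel, and nothing follows. The main point of this paper is that the $2^d$ inequalities are strong when taken together. We regard the parities of the subarrangements as a binary linear code, and we show that this code always contains a word whose bias toward even parity is large enough to be useful. The tools for finding it are adapted from coding theory. They are shortening, and the count of closed walks behind the lower bounds for small-bias sets and abelian Cayley graphs \cite{AGHP,alo-roi}.

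Section \ref{sec:prelim} collects definitions, counting identities, and Rokhlin's genus inequality. In Section \ref{sec:ineq}, we construct the branch surfaces and prove the inequality for subarrangements. Section \ref{sec:sg} contains the proofs of Theorems \ref{thm:sg} and \ref{thm:plane}, and Section \ref{sec:beck} contains the proof of Theorem \ref{thm:beck}.

\vspace{3mm}

\textbf{Convention.} Manifolds are topological and oriented, and embedded surfaces are locally flat. Logarithms are natural, and $\bE$ denotes expectation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Topological line arrangements}

\begin{definition}\label{def:arr}
A \textit{topological line arrangement} is a finite set $\cA$ of oriented locally flat $2$-spheres in $\bC P^2$, called \textit{lines}, with the following properties.
\begin{enumerate}
\item Each line represents the class $h=[\bC P^1]$.
\item Any two lines have exactly one common point.
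\item Each intersection point has an orientation-preserving topological chart onto a ball in $\bC^2$ in which the lines through the point are complex lines, with their complex orientations.
\end{enumerate}
We call $\cA$ a \textit{pencil} if all its lines have a common point.
\end{definition}

\begin{remark}
Condition (3) is what allows us to blow up the multiple points. The definition in \cite{sug} asks only for pairwise transversality and admits local links other than Hopf links. We do not treat those points. We assume nothing about smoothability, about knotting of the lines, or about the fundamental group of the complement.
\end{remark}

Following \cite{sug}, we write $\Sing(\cA)$ for the set of intersection points, $\cA_P$ for the set of lines through $P$, and $m_P=|\cA_P|\geq2$ for the multiplicity. Let $n_H$ be the number of intersection points on the line $H$, and put
\[
d=|\cA|,\qquad N=|\Sing(\cA)|,\qquad I=\sum_P m_P=\sum_H n_H .
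\]
Unless otherwise indicated, sums over $P$ run over all of $\Sing(\cA)$. For a subarrangement $\cB\subset\cA$, we set
\[
s_P(\cB)=|\cA_P\cap\cB|.
\]
This number may be $0$ or $1$.

\subsection{Counting identities}

If $\cA$ is not a pencil, then $d\geq3$, and the de Bruijn--Erd\H{o}s theorem \cite{bru-erd} states that
\begin{equation}\label{eq:dbe}
N\geq d.
\end{equation}
Counting ordered pairs of lines gives $\sum_Pm_P(m_P-1)=d(d-1)$. Since $I\geq d$ and $m_P^2\leq2m_P(m_P-1)$, we obtain
\begin{equation}\label{eq:count}
d^2\leq\sum_Pm_P^2\leq2d^2,\qquad N\leq d^2,\qquad I\leq d\sqrt{2N},
\end{equation}
where the last bound is the Cauchy--Schwarz inequality.

The following standard second moment estimate says that a subarrangement receives about its share of the lines at most points of high multiplicity.

\begin{lemma}\label{lem:var}
Let $\cB\subset\cA$ and $z=|\cB|/d$. Then
\[
\sum_P\bigl(s_P(\cB)-zm_P\bigr)^2\leq I .
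\]
\end{lemma}

\begin{proof}
Put $x_H=1-z$ for $H\in\cB$ and $x_H=-z$ otherwise. Then $\sum_Hx_H=0$ and $|x_H|\leq1$. As two distinct lines share exactly one point, the left-hand side equals
\[
\sum_P\Bigl(\sum_{H\in\cA_P}x_H\Bigr)^2=\Bigl(\sum_Hx_H\Bigr)^2+\sum_H(n_H-1)x_H^2\leq I. \qedhere
\]
\end{proof}

\subsection{Rokhlin's genus inequality}

We use one result from four-dimensional topology.

\begin{theorem}[Rokhlin \cite{rok}, Hsiang--Szczarba \cite{hsi-szc}]\label{thm:rokhlin}
Let $X$ be a closed simply connected $4$-manifold, and let $\Sigma\subset X$ be a closed connected oriented locally flat surface of genus $g$. If $[\Sigma]$ is divisible by $2$ in $H_2(X;\bZ)$, then
\[
b_2(X)+2g\geq\Bigl|\sigma(X)-\tfrac12[\Sigma]^2\Bigr| .
\]
\end{theorem}

Indeed, the double cover branched along $\Sigma$ has $b_1=0$, and the anti-invariant part of its second homology has rank $b_2(X)+2g$ and signature $\sigma(X)-\frac12[\Sigma]^2$. The original papers work with smooth surfaces. The argument applies to locally flat ones because they have normal bundles \cite[Section 9.3]{fre-qui}, so that the topological $G$-signature theorem \cite[Theorem 14B.2]{wall} is available. See \cite{lee-wil} for the locally flat statement.

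\section{An inequality for every subarrangement}\label{sec:ineq}

From now on, $\cA$ is a topological line arrangement that is not a pencil. For $\cB\subset\cA$, define
\[
F(\cB)=\sum_P(-1)^{s_P(\cB)}s_P(\cB).
\]
The aim of this section is an upper bound for $F$.

\subsection{The branch surface}

Blow up all $N$ intersection points, using the charts of Definition \ref{def:arr}. The result $X=\bC P^2\# N\overline{\bC P}{}^2$ is simply connected, with $b_2(X)=1+N$ and $\sigma(X)=1-N$. Let $E_P$ be the exceptional sphere over $P$, and let $e_P$ be its class. The proper transforms $\widetilde H$ of the lines are pairwise disjoint spheres with
\[
[\widetilde H]=h-\sum_{P\in H}e_P,\qquad[\widetilde H]^2=1-n_H .
\]
The spheres $\widetilde H$ and $E_P$ meet in one positive transverse point if $P\in H$, and are disjoint otherwise.

Fix a non-empty subarrangement $\cB$ with an even number $b$ of lines. Write $s_P=s_P(\cB)$ and
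\[
O=\{P\in\Sing(\cA)\mid s_P\text{ is odd}\},\qquad\nu=\sum_{P\in O}s_P .
\]

\begin{proposition}\label{prop:surface}
There is a closed connected oriented surface $\Sigma\subset X$ whose class is divisible by $2$ and which satisfies
\[
g(\Sigma)\leq\nu-|O|,\qquad[\Sigma]^2=b-\sum_Ps_P-|O|-2\nu .
\]
\end{proposition}

\begin{proof}
Take the spheres $\widetilde H$ for $H\in\cB$, together with the spheres $E_P$ for $P\in O$, and reverse the orientation of the latter. The total class is
\[
bh-\sum_{P\notin O}s_Pe_P-\sum_{P\in O}(s_P+1)e_P ,
\]
which is divisible by $2$. These $b+|O|$ spheres meet in exactly $\nu$ double points, all of them negative. Since $\sum_{H\in\cB}n_H=\sum_Ps_P$, the square of the class is
\[
\sum_{H\in\cB}(1-n_H)-|O|-2\nu=b-\sum_Ps_P-|O|-2\nu .
\]

At each double point, replace the two crossing disks by an annulus compatible with the orientations. We obtain an embedded surface in the same class, with Euler characteristic $2b+2|O|-2\nu$. Every $E_P$ with $P\in O$ meets some $\widetilde H$ with $H\in\cB$, so the number $c$ of components is at most $b$. The sum of their genera is
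\[
c-\tfrac12\bigl(2b+2|O|-2\nu\bigr)\leq\nu-|O| .
\]
Joining the components by $c-1$ tubes changes neither the class nor the total genus, and gives $\Sigma$.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{thm:parity}
Let $\cB\subset\cA$ have an even number of lines, and let $O$ be the set of points at which $s_P(\cB)$ is odd. Then
\[
F(\cB)\leq4N-5|O|+|\cB| .
\]
\end{theorem}

\begin{proof}
This is clear if $\cB$ is empty. Otherwise, Theorem \ref{thm:rokhlin} and Proposition \ref{prop:surface} give
\[
1+N+2\nu-2|O|\ \geq\ 1-N-\tfrac12\Bigl(b-\sum_Ps_P-|O|-2\nu\Bigr).
\]
Hence $\sum_Ps_P-2\nu\leq4N-5|O|+b$. The left-hand side is $F(\cB)$.
\end{proof}

The rest of the paper uses topology only through the following consequence.

\begin{corollary}\label{cor:parity}
For every $\cB\subset\cA$, we have $F(\cB)\leq8N$.
\end{corollary}

\begin{proof}
If $|\cB|$ is even, this follows from Theorem \ref{thm:parity} and \eqref{eq:dbe}. If $|\cB|$ is odd, choose $H\in\cB$, and put $\cB'=\cB\setminus\{H\}$ and $s'_P=s_P(\cB')$. Only the points on $H$ contribute to the difference
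\[
F(\cB)-F(\cB')=\sum_{P\in H}(-1)^{s'_P+1}(2s'_P+1).
\]
A term is negative if $s'_P$ is even, and at most $3s'_P$ if $s'_P$ is odd. Each line of $\cB'$ meets $H$ once, so $\sum_{P\in H}s'_P=|\cB'|$. Therefore $F(\cB)\leq4N+4|\cB'|\leq8N$.
\end{proof}

\section{Points of small multiplicity}\label{sec:sg}

In this section we compare two estimates for the \textit{parity excess}
\[
G(\cB)=\sum_P(-1)^{s_P(\cB)} .
\]
Corollary \ref{cor:parity} shows that $G(\cB)$ is small whenever most of the numbers $s_P(\cB)$ are large. On the other hand, a moment computation produces a large subarrangement with large parity excess. We abbreviate $L=\log d$. Note that $L>1$.

\subsection{An upper bound for the parity excess}

The function $F$ measures the rate at which $G$ changes when lines are deleted at random. Integrating this rate gives the following bound.

\begin{proposition}\label{prop:upper}
For every $\cB\subset\cA$ and $0<\varepsilon\leq\frac12$, we have
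\[
G(\cB)\leq32\varepsilon N+\sum_Pe^{-2\varepsilon s_P(\cB)} .
\]
\end{proposition}

\begin{proof}
Write $s_P=s_P(\cB)$. Let $\cB_\tau$ be obtained by keeping each line of $\cB$ independently with probability $\tau$. Then
\[
\bE\,y^{s_P(\cB_\tau)}=(1-\tau+\tau y)^{s_P}.
\]
Apply $y\frac{\partial}{\partial y}$, set $y=-1$, and sum over $P$. With $\psi(\tau)=\sum_P(1-2\tau)^{s_P}$, this gives
\[
\bE\,F(\cB_\tau)=-\tau\sum_{s_P>0}s_P(1-2\tau)^{s_P-1}=\frac\tau2\,\psi'(\tau).
\]
Corollary \ref{cor:parity} applies to every value of $\cB_\tau$. Thus $\psi'(\tau)\leq32N$ for $\frac12\leq\tau\leq1$, and
\[
G(\cB)=\psi(1)\leq32\varepsilon N+\psi(1-\varepsilon).
\]
Finally, $|1-2(1-\varepsilon)|=1-2\varepsilon\leq e^{-2\varepsilon}$.
\end{proof}

\subsection{A lower bound for the parity excess}

Very small subarrangements have large parity excess for the trivial reason that most of the $s_P$ vanish. To exclude them, we use a moment of $G$ whose order is low enough that their contribution is negligible.

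\begin{proposition}\label{prop:lower}
If $d\geq10^4$, there is a subarrangement $\cB$ with
\[
|\cB|\geq\frac d4\qquad\text{and}\qquad G(\cB)\geq\frac1{30}\sqrt{\frac{Nd}{L}} .
\]
\end{proposition}

\begin{proof}
Choose $\cB$ uniformly among all subsets of $\cA$. For points $P_1,\dots,P_j$, the expectation of $\prod_a(-1)^{s_{P_a}(\cB)}$ is $1$ if each line contains an even number of terms of the sequence, and is $0$ otherwise. Hence $\bE\,G^j$ is the number of sequences of length $j$ with this property. In particular, all moments of $G$ are non-negative.

Put $t=\lfloor d/(48L)\rfloor$ and $r=2t+1$. Since $d\geq10^4$, we have $d/(48L)\geq4$, and so
\[
1\leq\frac d{64L}\leq t\leq N .
\]
Counting only the sequences in which $t$ distinct points occur twice each, we get
\[
\bE\,G^{2t}\geq\binom Nt\frac{(2t)!}{2^t}\geq\Bigl(\frac Nt\Bigr)^t\Bigl(\frac{2t}e\Bigr)^{2t}2^{-t}\geq\Bigl(\frac{Nt}4\Bigr)^t .
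\]
Therefore
\begin{equation}\label{eq:moment}
\bigl(\bE|G|^r\bigr)^{1/r}\geq\bigl(\bE\,G^{2t}\bigr)^{1/(2t)}\geq\frac12\sqrt{Nt}\geq\frac1{16}\sqrt{\frac{Nd}L}.
\end{equation}

Let $G_+=\max\{G,0\}$. Since $r$ is odd and $\bE\,G^r\geq0$, we have $\bE|G|^r\leq2\,\bE\,G_+^r$. Let $\lambda$ be the maximum of $G_+$ over the subarrangements with at least $d/4$ lines. By Hoeffding's inequality, the event $|\cB|<d/4$ has probability at most $e^{-d/8}$. Moreover,
\[
|G|^r\leq N^r\leq d^{6t}\leq e^{d/8}.
\]
It follows that $\bE|G|^r\leq2(\lambda^r+1)\leq2(\lambda+1)^r$. As $r\geq3$, comparison with \eqref{eq:moment} yields
\[
\lambda+1\geq\frac{2^{-1/3}}{16}\sqrt{\frac{Nd}L}\geq\frac1{21}\sqrt{\frac{Nd}L}.
\]
By \eqref{eq:dbe}, $\sqrt{Nd/L}\geq d/\sqrt L>3000$. Hence $\lambda\geq\frac1{30}\sqrt{Nd/L}$.
\end{proof}

\subsection{The Sylvester--Gallai type theorem}

\begin{proof}[Proof of Theorem \ref{thm:sg}]
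Put $R=150\,d^{1/4}L^{3/4}$, and let $N_<$ be the number of intersection points with $m_P<R$. If $N_<\geq N/2$, then $N_<\geq\frac12\sqrt{Nd}$ by \eqref{eq:dbe}, and we are done.

Suppose that $N_<<N/2$. Then \eqref{eq:count} gives $\frac12NR^2\leq2d^2$, that is,
\begin{equation}\label{eq:sqrtN}
\sqrt N\leq\frac{2d}R .
\end{equation}
Since $N\geq d$, we have $R\leq2\sqrt d$. This implies $d\geq75^4>10^4$ and $R\leq d$.

Take $\cB$ as in Proposition \ref{prop:lower}, and write $s_P=s_P(\cB)$ and $z=|\cB|/d\geq\frac14$. A point with $m_P\geq R$ and $s_P<R/8$ satisfies $zm_P-s_P>R/8$. By Lemma \ref{lem:var} and \eqref{eq:count}, the number of such points is at most
\[
\frac{64I}{R^2}\leq\frac{91\,d\sqrt N}{R^2}.
\]

We apply Proposition \ref{prop:upper} with $\varepsilon=4L/R=\frac4{150}(L/d)^{1/4}<\frac12$. The term $e^{-2\varepsilon s_P}$ is always at most $1$, and it is at most $1/d$ if $s_P\geq R/8$. Therefore
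\[
G(\cB)\leq\frac{128LN}R+N_<+\frac{91\,d\sqrt N}{R^2}+\frac Nd .
\]
By \eqref{eq:sqrtN} and $R\leq d$,
\[
\frac{128LN}R\leq\frac{256\,Ld\sqrt N}{R^2},\qquad\frac Nd\leq\frac{2\sqrt N}R\leq\frac{2\,d\sqrt N}{R^2}.
\]
Combining these estimates with the choice of $\cB$, we obtain
\[
\frac1{30}\sqrt{\frac{Nd}L}\leq N_<+\frac{349\,Ld\sqrt N}{R^2}=N_<+\frac{349}{150^2}\sqrt{\frac{Nd}L}.
\]
Since $349/150^2<1/60$, the theorem follows.
\end{proof}

\begin{remark}
We expect that $1/4$ is the best exponent that Theorem \ref{thm:parity} can give. The reason is only heuristic. For a uniformly random $\cB$, the mean of $F(\cB)$ is $0$, while the mean of $4N-5|O|$ is $3N/2$. If the parities at different points behaved like independent signs, the maximum of $F$ over the $2^d$ subarrangements would have order $d^{3/2}$. When the multiplicities have order $m$, this exceeds $N\approx d^2/m^2$ only if $m$ is at least of order $d^{1/4}$.
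\end{remark}

\subsection{Subarrangements of finite projective planes}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We may assume that $d>q+1$, so that the lines do not form a pencil. Keep the notation $L$, $R$, $N_<$ of the previous proof. We claim that
\begin{equation}\label{eq:claim}
d<2(q+1)R .
\end{equation}

Suppose not. Then $d\geq300\,q\,d^{1/4}L^{3/4}$, and hence
\begin{equation}\label{eq:big}
d\geq300q,\qquad d^{3/2}\geq90000\,q^2L^{3/2}.
\end{equation}
For each of the $v=q^2+q+1$ points $Q$ of the finite plane, let $m_Q\geq0$ be the number of chosen lines through $Q$. Then $\sum_Qm_Q=d(q+1)$ and $\sum_Qm_Q^2=d^2+dq$. The mean $\overline m=d(q+1)/v$ satisfies
\[
\overline m\geq\frac d{q+1}\geq2R,\qquad v\,\overline m^{\,2}\geq d^2 .
\]
Thus $\sum_Q(m_Q-\overline m)^2\leq dq$, and the number of points with $m_Q<R$ is at most
\[
\frac{4dq}{\overline m^{\,2}}\leq\frac{4q(q+1)^2}d\leq\frac{9q^3}d\leq\frac{q^2}2 .
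\]
All other points of the plane are intersection points of the arrangement. Hence $N\geq q^2/2$ and $N_<\leq9q^3/d$. Theorem \ref{thm:sg} now gives
\[
\frac q{60}\sqrt{\frac d{2L}}\leq\frac{9q^3}d,
\]
so $d^{3/2}\leq764\,q^2L^{1/2}$. This contradicts \eqref{eq:big} and proves \eqref{eq:claim}.

Since $2(q+1)\leq3q$, inequality \eqref{eq:claim} gives $d<450^{4/3}q^{4/3}L$. Finally, $d\leq v\leq q^3$, so $L\leq3\log q$.
\end{proof}

\section{The number of intersection points}\label{sec:beck}

The argument of Section \ref{sec:sg} gives nothing once there are many points of small multiplicity. In this section we use Corollary \ref{cor:parity} in another way, which tolerates them. We force even parity at about $d/8$ chosen points by linear equations, and we average over the solutions.

\subsection{Subarrangements with prescribed parities}

The linear equations may create unwanted correlations at the other points. We remove these by discarding a limited number of lines. The \textit{weight} of a vector over $\bF_2$ is the number of its non-zero coordinates.

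\begin{lemma}\label{lem:short}
Let $W\subset\bF_2^{\cA}$ be a subspace. There is a subset $\cZ\subset\cA$ with $|\cZ|\leq2\dim W$ such that the image of $W$ under the coordinate projection to $\bF_2^{\cA\setminus\cZ}$ contains no vector of weight two.
\end{lemma}

\begin{proof}
Start with $\cZ=\emptyset$. As long as the image of $W$ contains a vector of weight two, add the support of this vector to $\cZ$. Each step adds two elements and lowers the dimension of the image by at least one.
\end{proof}

\begin{proposition}\label{prop:rich}
Let $T\subset\Sing(\cA)$ with $|T|\leq d/4$. Then
\[
\frac12\sum_{P\in T}m_P\leq17N+dN^{1/4}.
\]
\end{proposition}

\begin{proof}
Let $W\subset\bF_2^{\cA}$ be spanned by the indicator vectors of the sets $\cA_P$ for $P\in T$. Take $\cZ$ as in Lemma \ref{lem:short}, so that $|\cZ|\leq d/2$, and let $V\subset\bF_2^{\cA\setminus\cZ}$ be the image of $W$. For every $P\in\Sing(\cA)$, let $u_P$ be the indicator vector of $\cA_P\setminus\cZ$. Then $u_P\in V$ for $P\in T$. For $H\notin\cZ$, let $\delta_H$ be the corresponding basis vector.

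We identify a subset $\cB\subset\cA\setminus\cZ$ with its indicator vector. The number $\frac12\bigl(1-(-1)^{\langle\delta_H,\cB\rangle}\bigr)$ is $1$ if $H\in\cB$ and $0$ otherwise. Therefore
\[
F(\cB)=\frac12\sum_P\ \sum_{H\in\cA_P\setminus\cZ}\Bigl((-1)^{\langle u_P,\cB\rangle}-(-1)^{\langle u_P+\delta_H,\cB\rangle}\Bigr).
\]
Choose $\cB$ uniformly in $V^\perp$. The expectation of $(-1)^{\langle u,\cB\rangle}$ is $1$ if $u\in V$, and $0$ otherwise. For a fixed $P$, at most one line $H\notin\cZ$ satisfies $u_P+\delta_H\in V$, because $V$ has no vector of weight two. Together with Corollary \ref{cor:parity}, this gives
\[
8N\geq\bE\,F(\cB)\geq\frac12\sum_{P\in T}|\cA_P\setminus\cZ|-\frac N2 .
\]
In other words,
\begin{equation}\label{eq:17}
\sum_{P\in T}\bigl(m_P-s_P(\cZ)\bigr)\leq17N .
\end{equation}

It remains to bound the contribution of the discarded lines. Put $z=|\cZ|/d\leq\frac12$. By Lemma \ref{lem:var}, the Cauchy--Schwarz inequality, and \eqref{eq:count},
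\[
\sum_{P\in T}s_P(\cZ)\leq z\sum_{P\in T}m_P+\sqrt{|T|\,I}\leq\frac12\sum_{P\in T}m_P+dN^{1/4}.
\]
Adding this to \eqref{eq:17} proves the proposition.
\end{proof}

\subsection{The Beck type theorem}

To apply Proposition \ref{prop:rich}, we need many points of high multiplicity.

\begin{lemma}\label{lem:many}
Suppose that $m_P\leq d/8$ for all $P$. Then more than $d/8$ points have multiplicity at least $d/\sqrt{8N}$.
\end{lemma}

\begin{proof}
Two points lie on at most one common line. Hence every set $U$ of intersection points satisfies
\begin{equation}\label{eq:bonf}
\sum_{P\in U}m_P-\binom{|U|}2\leq d .
\end{equation}
Call a point \textit{large} if $m_P>2\sqrt d$. A set of $j=\lceil\sqrt d\rceil$ large points would make the left-hand side of \eqref{eq:bonf} greater than $j\bigl(2\sqrt d-\frac12\sqrt d\bigr)>d$. Thus there are fewer than $\sqrt d$ large points. By \eqref{eq:bonf} again, their multiplicities add up to at most $3d/2$. So they contribute at most $3d^2/16$ to $\sum_Pm_P^2$.

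The points with $m_P<d/\sqrt{8N}$ contribute at most $d^2/8$. By \eqref{eq:count}, the remaining points contribute at least $11d^2/16$. Each of them contributes at most $4d$, so there are at least $11d/64>d/8$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:beck}]
Since $k\geq1$, the arrangement is not a pencil. Let $P_0$ be a point of maximal multiplicity $\mu\leq d-k$.

First suppose that $\mu>d/8$. Choose $j=\min\{\mu,d-\mu\}$ lines not through $P_0$, and note that $j\geq k/8$. Each of them meets the lines through $P_0$ in $\mu$ distinct points, and any two of them share one point. Hence
\[
N\geq j\mu-\binom j2\geq\frac{j\mu}2\geq\frac{kd}{128}.
\]

Now suppose that $\mu\leq d/8$, so that $d\geq16$. By Lemma \ref{lem:many}, there is a set $T$ of $\lceil d/8\rceil\leq d/4$ points of multiplicity at least $d/\sqrt{8N}$. Proposition \ref{prop:rich} gives
\[
\frac{d^2}{46\sqrt N}\leq\frac12\cdot\frac d8\cdot\frac d{\sqrt{8N}}\leq17N+dN^{1/4}.
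\]
If $N<d^{4/3}/400$, then the left-hand side is greater than $\frac{20}{46}d^{4/3}>0.43\,d^{4/3}$, whereas the right-hand side is less than
\[
\Bigl(\frac{17}{400}+\frac1{\sqrt{20}}\Bigr)d^{4/3}<0.27\,d^{4/3}.
\]
This contradiction shows that $N\geq d^{4/3}/400$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ace-gol} P. Aceto and M. Golla, \textit{Topological line arrangements with high multiplicities}, arXiv:2607.09398.

\bibitem{AMP} P. Aceto, D. McCoy and J. Park, \textit{Smooth realizations of line configurations}, arXiv:2607.09439.

\bibitem{AGHP} N. Alon, O. Goldreich, J. H{\aa}stad and R. Peralta, \textit{Simple constructions of almost $k$-wise independent random variables}, Random Structures Algorithms \textbf{3} (1992), 289--304.

\bibitem{alo-roi} N. Alon and Y. Roichman, \textit{Random Cayley graphs and expanders}, Random Structures Algorithms \textbf{5} (1994), 271--284.

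\bibitem{beck} J. Beck, \textit{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica \textbf{3} (1983), 281--297.

\bibitem{bru-erd} N. G. de Bruijn and P. Erd\H{o}s, \textit{On a combinatorial problem}, Indag. Math. \textbf{10} (1948), 421--423.

\bibitem{fre-qui} M. H. Freedman and F. Quinn, \textit{Topology of $4$-manifolds}, Princeton Mathematical Series 39, Princeton University Press, 1990.

\bibitem{gol-pok} M. Golla and P. Pokora, \textit{Topological inequalities for conic-line arrangements with some prescribed singularities}, arXiv:2610.12192.

\bibitem{hir} F. Hirzebruch, \textit{Arrangements of lines and algebraic surfaces}, Arithmetic and geometry, Vol. II, Progr. Math. 36, Birkh\"auser, 1983, 113--140.

\bibitem{hsi-szc} W.-C. Hsiang and R. H. Szczarba, \textit{On embedding surfaces in four-manifolds}, Algebraic topology, Proc. Sympos. Pure Math. 22, Amer. Math. Soc., 1971, 97--103.

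\bibitem{lee-wil} R. Lee and D. M. Wilczy\'nski, \textit{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. \textbf{119} (1997), 1119--1137.

\bibitem{rok} V. A. Rokhlin, \textit{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971), 39--48.

\bibitem{rub-sta} D. Ruberman and L. Starkston, \textit{Topological realizations of line arrangements}, Int. Math. Res. Not. IMRN (2019), no. 8, 2295--2331.

\bibitem{sug} S. Sugawara, \textit{Topological line arrangements and their topological invariants}, arXiv:2607.23570.

\bibitem{toth} C. D. T\'oth, \textit{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica \textbf{35} (2015), 95--126.

\bibitem{wall} C. T. C. Wall, \textit{Surgery on compact manifolds}, 2nd ed., Math. Surveys Monogr. 69, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
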